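\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm, mathrsfs}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\cald}{\mathcal{D}}
\newcommand{\calv}{\mathcal{V}}
\newcommand{\calu}{\mathcal{U}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Quasi-isometric rigidity of the handlebody group]{Quasi-isometric rigidity and the coarse co-Hopfian property of the handlebody group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every coarse embedding of the handlebody group of genus at least three into itself is at bounded distance from a left translation.
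It follows that the handlebody group is quasi-isometrically rigid.
We also determine which products of free groups embed coarsely into it, and thereby settle a conjecture of Hagen and Sisto.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be an orientable handlebody of genus $g\geq 2$, and let $S$ be its boundary.
We write $\Mod^*(S)$ for the group of isotopy classes of all self-homeomorphisms of $S$.
The {\it handlebody group} $\calh=\calh_g$ consists of the classes that extend over $M$.
It is finitely generated \cite{waj}.
An essential simple closed curve in $S$ bounding a disk in $M$ is called a {\it meridian}.
The {\it disk complex} $\cald$ has the isotopy classes of meridians as vertices and the sets of pairwise disjoint meridians as simplices.
For $g\geq 3$, Korkmaz-Schleimer \cite{ks} identify its automorphism group with $\calh$.
Hensel \cite{hensel} proves that injective homomorphisms from finite index subgroups of $\calh$ into $\Mod^*(S)$ are conjugations, and Hensel-Horbez \cite{hho} prove that $\calh$ is rigid for measure equivalence.

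A map $f$ between finitely generated groups is a {\it coarse embedding} if there are non-decreasing functions $\alpha_-$, $\alpha_+$ tending to infinity with
\[\alpha_-(d(x,y))\leq d(f(x),f(y))\leq \alpha_+(d(x,y))\]
for all $x$ and $y$.
Injective homomorphisms and quasi-isometric embeddings are examples.
Quasi-isometric rigidity of $\Mod^*(S)$ is due to Hamenst\"adt \cite{ham} and Behrstock-Kleiner-Minsky-Mosher \cite{bkmm}, and Bowditch \cite{bow-mcg} extends it to quasi-isometric self-embeddings.
These arguments do not carry over to $\calh$.
For $g\geq 3$, this group is exponentially distorted in $\Mod^*(S)$ and has exponential Dehn function \cite{hh1}, \cite{hh2}, so that it admits no coarse median.
As far as we know, its quasi-isometric rigidity has remained open.
We prove it in the following stronger form.

\begin{thm}\label{thm-main}
Suppose $g\geq 3$. Then
\begin{enumerate}
\item for any coarse embedding $f\colon \calh\to\calh$, there is a unique $h\in\calh$ such that $f$ is at bounded distance from $x\mapsto hx$. The bound depends only on $g$, the word metric and $\alpha_\pm$.
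\item any finitely generated group quasi-isometric to $\calh$ has a homomorphism into $\calh$ with finite kernel and finite index image.
\end{enumerate}
\end{thm}

We make no such claim in genus two.
Hagen-Sisto \cite{hs} compute the largest $n$ for which $F_2^n$ embeds coarsely into the mapping class group or the Torelli group.
They conjecture that the largest $n$ for which $F_2^n$ embeds quasi-isometrically into $\calh_g$ is $g-1$.
Their conjecture follows from our second theorem.

\begin{thm}\label{thm-rank}
Suppose $g\geq 2$. Then $F_2^{g-1}$ embeds quasi-isometrically into $\calh_g$, and $F_2^{g}$ does not embed coarsely into $\calh_g$.
\end{thm}

The plan for Theorem \ref{thm-main} comes from Kida's proof \cite{kida} that the Johnson kernel is co-Hopfian.
There, a map given on curves of one type is extended to the remaining curves, injective maps are shown to be onto on links because the local pieces leave no spare room, and connectivity spreads surjectivity over the whole complex.
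We follow these steps in Sections \ref{sec-psi} and \ref{sec-disk}.
The bi-infinite lines of \cite{kida}, which have no proper self-embeddings, are replaced by flats of Dehn twists.

Most of the work lies in showing that a coarse embedding preserves these flats.
We do this by studying the subgroups $F_2^{g-1}\times\Z^{2g-2}$ of $\calh$.
The difficulty is that a free subgroup of $\calh$ can act on two one-holed tori at once, namely the two sides of an $I$-bundle in $M$, although it cannot act on one alone.
Several ideas are borrowed.
Counting in the pants graph to obtain bilipschitz subsets of an asymptotic cone is the method of \cite{hs}, and the rigidity of products of trees in such cones is due to Bowditch \cite{bow-mcg}.
Our use of random rays is modeled on Kaimanovich's ray criterion \cite{kai}, and our use of triples of boundary points on arguments of Adams \cite{adams} and Kida \cite{kida-me}.

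Section \ref{sec-pre} collects notation, known results and a counting lemma.
In Section \ref{sec-ray}, we study random rays in products of trees and prove Theorem \ref{thm-rank}.
In Section \ref{sec-tree}, we show that certain flats of Dehn twists are sent close to such flats.
Section \ref{sec-psi} produces an injective simplicial map of $\cald$, and Section \ref{sec-disk} shows that it is an automorphism.
Theorem \ref{thm-main} is deduced in Section \ref{sec-proof}.

\section{Preliminaries}\label{sec-pre}

\subsection{Terminology}

We put $G=\Mod^*(S)$, $k=g-1$ and $m=2g-2$, and fix a word metric $d$ on $G$.
The letter $C$ stands for positive constants depending only on $g$ and the choices made in this section.
Curves and subsurfaces are essential and are taken up to isotopy.
A {\it multicurve} $\tau$ is a set of pairwise disjoint curves, and $A_\tau$ is the free abelian group generated by the Dehn twists $t_c$ with $c\in\tau$.
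The complexity of a surface of genus $a$ with $b$ boundary components is $\xi=3a+b-3$, and $\xi$ is summed over components. Thus $\xi(S)=k+m$.

A {\it domain} is a connected subsurface of $S$ other than a pair of pants.
Annuli are identified with their core curves.
Two domains are {\it disjoint} if they are distinct and have disjoint representatives, so a non-annular domain is disjoint from its boundary curves.
Domains that are neither disjoint nor nested {\it overlap}.
A multicurve {\it crosses} a domain if it cannot be isotoped off it.
Thus $\partial V$ crosses $W$ exactly when $V$ overlaps $W$ or is properly nested in $W$.

A non-annular domain is {\it wide} if it is not a one-holed torus, that is, if $|\chi|\geq 2$.
At most $k$ wide domains are pairwise disjoint.
Let $V_1,\ldots,V_n$ be disjoint subsurfaces whose components are non-annular domains, with $\sum|\chi(V_i)|=2g-2$.
The domains disjoint from all $V_i$ then form a multicurve $\tau$, and
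\begin{equation}\label{eq-count}
|\tau|=k+m-\sum_i\xi(V_i).
\end{equation}

\subsection{Subsurface projections}

Fix a marking $\mu_0$ of $S$.
For $x\in G$ and a domain $W$, let $\pi_W(x)$ be the projection of $x\mu_0$ to the curve graph $\calc(W)$, and let $d_W$ denote the distance between projections.
We put $[u]_K=u$ if $u\geq K$, and $[u]_K=0$ otherwise.
The following facts are proved in \cite{mm1}, \cite{mm2} and \cite{beh}, where $B$ depends only on $g$.
\begin{enumerate}
\item[(P1)] The graphs $\calc(W)$ are uniformly hyperbolic, and $d_W\leq Cd+C$. For a curve $c$, the graph $\calc(c)$ is uniformly quasi-isometric to a line, on which $t_c$ has translation length one.
\item[(P2)] For each large $K$, the sum $\sum_W[d_W(x,y)]_K$ agrees with $d(x,y)$ up to multiplicative and additive constants depending on $K$.
\item[(P3)] If $V$ and $W$ overlap, then $\min\{d_V(x,\partial W),d_W(x,\partial V)\}\leq B$.
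\item[(P4)] If $V$ is properly nested in $W$ and $d_V(x,y)>B$, then any geodesic from $\pi_W(x)$ to $\pi_W(y)$ passes within $B$ of $\partial V$.
\end{enumerate}
We fix $K_0$ large compared with $B$ and the hyperbolicity constant.
By (P3) and (P4), if $d_V(x,y)\geq K_0$ and $\partial V$ crosses $W$, then
\begin{equation}\label{eq-near}
d_W(x,\partial V)\leq d_W(x,y)+C.
\end{equation}
A curve $c$ is {\it $D$-short} at $x$ if $d_W(x,c)\leq D$ for every $W$ crossed by $c$.
Only finitely many curves are $D$-short at $1$ (see Section 3 of \cite{bkmm}).

\begin{lem}\label{lem-flat}
Let $\tau$ be a multicurve, and let $Z\subset G$ satisfy $\diam\pi_W(Z)\leq D$ for all $W\notin\tau$.
Then for some $D'$ depending only on $D$,
\begin{enumerate}
\item a ball of radius $r$ contains at most $D'(r+1)^{|\tau|}$ points of $Z$;
\item if $\pi_c(Z)$ is unbounded, then $c$ is $D'$-short at each point of $Z$.
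\end{enumerate}
Moreover, $Z$ lies in a bounded neighborhood of $A_\tau$.
\end{lem}

\begin{proof}
By (P2), two points of $Z$ with close projections to all curves of $\tau$ are close. Together with (P1), this gives (i).
Assertion (ii) follows from \eqref{eq-near}.
Given $z\in Z$, choose $t\in A_\tau$ with $d_c(t,z)\leq C$ for all $c\in\tau$.
For $W\notin\tau$, both $d_W(1,t)$ and $d_W(1,z)$ are bounded independently of $W$ and $z$, so (P2) bounds $d(t,z)$.
\end{proof}

We say that a non-annular domain $V$ {\it separates} $Z\subset G$ from $Z'\subset G$ if every geodesic joining two points of $\pi_V(Z)$ is at distance at least $K_0$ from every geodesic joining two points of $\pi_V(Z')$.

\begin{lem}\label{lem-sep}
The following assertions hold.
\begin{enumerate}
\item If $V$ separates $\{z_{00},z_{01}\}$ from $\{z_{10},z_{11}\}$ and $W$ separates $\{z_{00},z_{10}\}$ from $\{z_{01},z_{11}\}$, then $V$ and $W$ are disjoint.
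\item Suppose that $V$ separates $Z$ from $Z'$ and that each point of $Z$ is within $r$ of $Z'$. Then $\diam\pi_W(Z)\leq Cr+C$ for every $W$ not disjoint from $V$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Thinness of quadrilaterals excludes $V=W$.
If the domains are not disjoint, we may therefore assume that $\partial W$ crosses $V$.
For some $a$, the set $\pi_V(\partial W)$ is far from a geodesic joining $\pi_V(z_{a0})$ and $\pi_V(z_{a1})$.
Then (P3) or (P4) gives $d_W(z_{a0},z_{a1})<K_0$, a contradiction.

(ii) For $z\in Z$, choose $z'\in Z'$ within $r$ of it, so that $d_W(z,z')\leq Cr+C$ for all $W$.
If $\partial V$ crosses $W$, apply \eqref{eq-near}.
If $W=V$, note that all geodesics from $\pi_V(Z)$ to $\pi_V(Z')$ pass uniformly close to one point.
If $W$ is properly nested in $V$, then $\partial W$ is far from all geodesics joining points of $\pi_V(Z)$, or from all those joining points of $\pi_V(Z')$.
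By (P4), one of $\pi_W(Z)$ and $\pi_W(Z')$ has diameter at most $C$.
\end{proof}

\subsection{Known results}

Let $\mu\colon G^3\to G$ be the centroid of \cite{bm}.
For each $W$, the projection $\pi_W(\mu(x,y,z))$ is uniformly close to a center of the triangle $\pi_W(x)$, $\pi_W(y)$, $\pi_W(z)$.

\begin{thm}[\cite{bhs1}, \cite{bhs2}, \cite{vokes}]
Let $\mathfrak{S}$ be a $G$-invariant family of non-annular domains, closed under passing to larger domains.
There is a left-invariant pseudo-metric on $G$, bounded by $Cd$, that satisfies {\rm (P2)} with the sum taken over $\mathfrak{S}$.
The map $\mu$ is a coarse median for it, of rank at most the maximal number of pairwise disjoint members of $\mathfrak{S}$.
\end{thm}

We use three such pseudo-metrics: $\rho$ for all non-annular domains, $\hat\rho$ for the wide domains, and $\check\rho$ for the non-annular domains other than four-holed spheres.
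Thus $\rho$ is the distance in the pants graph up to quasi-isometry, and
\begin{equation}\label{eq-rho}
\rho\leq C(\hat\rho+\check\rho)+C.
\end{equation}

Given a non-principal ultrafilter and scales $s_q\to\infty$, let $\calu$ be the ultralimit of $(G,\hat\rho/s_q)$, taken over all sequences, with infinite distances allowed.
It is a median algebra under $\mu$.
Its {\it components}, the classes of points at finite distance, are convex and are asymptotic cones of $(G,\hat\rho)$.

\begin{thm}[\cite{bow-cm}; Sections 4 and 6 of \cite{bow-mcg}]\label{thm-bow}
Each component of $\calu$ is bilipschitz equivalent to a complete median metric space of rank at most $k$, with the same median.
If $k\geq 2$ and $\Theta$ is a complete $\mathbb{R}$-tree all of whose points have valence at least three, then any bilipschitz embedding of $\Theta^k$ into a component is a median homomorphism with convex image.
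\end{thm}

We recall some standard notions for median algebras \cite{bow-cm}.
A {\it half-space} is a convex set with convex complement, and any two points are separated by one.
A half-space {\it cuts} a set if both it and its complement meet the set.
Two half-spaces {\it cross} if all four intersections of them and their complements are non-empty.
By the Helly property and the rank bound, no $k+1$ pairwise crossing half-spaces cut one component of $\calu$.
A closed convex subset of a component has a nearest point retraction, called the {\it gate}, which is a median homomorphism.
A half-space cutting the subset contains a point if and only if it contains its gate.

\begin{thm}[Sections 4 and 5 of \cite{bbf}]\label{thm-bbf}
There are a finite index subgroup $G_0$ of $G$, a partition of the non-annular domains into finitely many $G_0$-invariant families $\mathbf{Y}_j$, and hyperbolic $G_0$-graphs $(X_j,d_j)$ with base points $o_j$, with the following properties.
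The graphs $\calc(V)$ with $V\in\mathbf{Y}_j$ are equivariantly embedded in $X_j$ as convex subsets.
The nearest point projection to $\calc(V)$ sends $xo_j$ uniformly close to $\pi_V(x)$.
Writing $d_V$ also for distances between these projections, we have $\sum_{V\in\mathbf{Y}_j}[d_V]_K\leq Cd_j+C$ for all large $K$.
\end{thm}

We put $\calh_0=\calh\cap G_0$ and $d_j(x,y)=d_j(xo_j,yo_j)$ for $x,y\in G_0$.
A {\it cut system} is a set of $g$ disjoint meridians with connected complement.

\begin{thm}\label{thm-known}
Suppose $g\geq 3$.
\begin{enumerate}
\item {\rm (\cite{ks})} The natural homomorphism $\calh\to\mathrm{Aut}(\cald)$ is an isomorphism.
\item {\rm (\cite{waj})} Any two cut systems are joined by a sequence of cut systems, each obtained from the preceding one by replacing one curve with a disjoint one.
\item {\rm (\cite{mcc})} If a non-zero power of $t_c$ lies in $\calh$, then $c$ is a meridian.
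\item {\rm (\cite{sha})} If $R$ and $R'$ are connected orientable surfaces with non-empty boundary and $\xi(R)=\xi(R')\geq 3$, then any injective simplicial map $\calc(R)\to\calc(R')$ is induced by a homeomorphism.
\end{enumerate}
\end{thm}

\subsection{Counting}

An estimate of the type (i) below appears in \cite{hs}.
Assertion (ii) is where we use that maps take values in $\calh$.

\begin{lem}\label{lem-count}
Fix a large $K$ and $\epsilon>0$.
There is $\delta>0$ such that for all large $r$, any $x\in G$ and any one-holed torus $Y$, each of the following sets has at most $e^{\epsilon r}$ elements:
\begin{enumerate}
\item the set of $y\in G$ with $d(x,y)\leq r$ and $\rho(x,y)\leq\delta r$;
\item the set of $y\in\calh$ with $d(x,y)\leq r$ and $\sum_{V\neq Y}[d_V(x,y)]_K\leq\delta r$, where $V$ runs over non-annular domains.
\end{enumerate}
\end{lem}

\begin{proof}
(i) A resolution of a hierarchy joins $x\mu_0$ to $y\mu_0$ by at most $Cr$ steps of bounded length, and the base of the marking changes at most $q=\lceil C\delta r+C\rceil$ times (Sections 5, 6 and 8 of \cite{mm2}).
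At most $C(t+1)^{k+m}$ markings have the same base as a given marking and lie within distance $t$ of it.
For any $\lambda>0$, the number of elements $y$ is therefore at most
\[\sum_{t_0+\cdots+t_q\leq Cr}\ \prod_{a=0}^q C(t_a+1)^{k+m}\leq e^{\lambda Cr}\Bigl(C\sum_{t\geq 0}(t+1)^{k+m}e^{-\lambda t}\Bigr)^{q+1}.\]
Choose $\lambda$ small, and then $\delta$ small.

(ii) Let $\Mod(Y)$ be the group of mapping classes supported in $Y$.
We first show that $\Mod(Y)\cap\calh$ fixes a curve in $Y$.
The kernel $\Lambda$ of $H_1(S;\mathbb{Q})\to H_1(M;\mathbb{Q})$ is an $\calh$-invariant Lagrangian subspace, so $\ell=\Lambda\cap H_1(Y;\mathbb{Q})$ has dimension at most one.
If $\ell\neq 0$, it determines an invariant curve.
If $\ell=0$, then $\Lambda$ projects onto $H_1(Y;\mathbb{Q})$, while $(u-1)\Lambda\subset\ell=0$ for $u\in\Mod(Y)\cap\calh$.
Such $u$ acts trivially on $H_1(Y)$ and fixes every curve in $Y$.
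The stabilizer of a curve $c$ in $\Mod(Y)$ contains $\langle t_c,t_{\partial Y}\rangle$ with index two.
By (P1), a coset $(\Mod(Y)\cap\calh)y$ thus meets a ball of radius $r$ in at most $C(r+1)^2$ points.

Let $y$ be as in (ii).
If $d_Y(x,y)<K_0$, put $u=1$.
Otherwise choose $u\in\Mod(Y)$ with $d_W(x,uy)\leq C$ for $W=\partial Y$ and for all $W$ nested in $Y$.
If $\partial Y$ crosses $W$, then \eqref{eq-near} gives
\[d_W(x,uy)\leq d_W(x,\partial Y)+d_{u^{-1}W}(\partial Y,y)\leq d_W(x,y)+d_{u^{-1}W}(x,y)+C.\]
The remaining projections of $y$ are unchanged by $u$.
In both cases, the distance formulas give $d(x,uy)\leq C'r$ and $\rho(x,uy)\leq C'\delta r+C'$, where $C'$ depends on $K$.
By (i), the element $uy$ takes at most $e^{\epsilon r/2}$ values if $\delta$ is small.
Each value determines the coset $(\Mod(Y)\cap\calh)y$.
\end{proof}

\section{Random rays}\label{sec-ray}

Let $T$ be the free group on two generators.
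An element of $T$ is {\it positive} if it is a product of the generators without inverses.
A {\it random ray} is the sequence $\omega(t)$, $t\geq 0$, of partial products of independent, uniformly chosen generators.
We put
\[\Gamma=T_1\times\cdots\times T_n\times A,\qquad T_i=T,\quad A=\Z^l,\]
and denote by $\Gamma_i$ the product of the factors other than $T_i$.
Fix $L\geq 1$.
A map $F\colon\Gamma\to\calh_0$ is {\it admissible} if it is $L$-Lipschitz for $d$ and at most $L$-to-one.
This section proves the following:

\begin{prop}\label{prop-ray}
The following assertions hold.
\begin{enumerate}
\item If an admissible map exists, then $n\leq k$.
\item If $(n,l)=(k,m)$ and $\omega$ is a random ray in some $T_i$, then
\[\E\,\check\rho(F(1),F(\omega(t)))=o(t)\]
as $t\to\infty$, uniformly over all admissible maps $F$.
\end{enumerate}
\end{prop}

\subsection{Stationary measures}

Let $\mathscr{X}$ be the space of admissible maps with $F(1)=1$.
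It is compact under pointwise convergence, and $\Gamma$ acts on it by $F^\gamma(x)=F(\gamma)^{-1}F(\gamma x)$.
Let $\omega_1,\ldots,\omega_n$ be independent random rays in $T_1,\ldots,T_n$.
A probability measure $\nu$ on $\mathscr{X}$ is {\it stationary} if it is $A$-invariant and, for each $i$, the map $F^{\omega_i(1)}$ has law $\nu$ when $F$ does.

Such measures arise as follows.
Take $F_q\in\mathscr{X}$ and boxes $Q_q\subset\mathbb{N}^n\times\Z^l$ all of whose side lengths tend to infinity.
Let $\nu_q$ be the law of $F_q^\gamma$, where
\begin{equation}\label{eq-avg}
\gamma=\omega_1(s_1)\cdots\omega_n(s_n)v,\qquad (s_1,\ldots,s_n,v)\ \text{uniform in}\ Q_q.
\end{equation}
Any weak limit of $\nu_q$ is stationary.

We fix a stationary $\nu$, and statements about $F$ are understood almost everywhere.
Fix $i$ and $j$, and put $\omega=\omega_i$.
A bounded measurable function $u$ with $u(F)\leq\E\,u(F^{\omega(1)})$ satisfies $u(F^{\omega(1)})=u(F)$ almost surely.
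Indeed, integration turns the inequality into an equality, and the mean square of $u(F^{\omega(1)})-u(F)$ then vanishes.

By the subadditive ergodic theorem, $\lambda=\lim_t d_j(1,F(\omega(t)))/t$ exists.
Applying the last remark to $u(F)=\E\lambda$ and using martingale convergence, we see that $\lambda$ depends only on $F$ and does not change along $\omega$.
Suppose $\lambda>0$.
The path $F(\omega(t))o_j$ has bounded steps and linear speed.
It therefore converges to some $\zeta\in\partial X_j$, and it is within $o(t)$ of the point at distance $\lambda t$ on a ray from $o_j$ to $\zeta$ (see Section 7 of \cite{kai}).
Here rays and lines in $X_j$ are $(1,C)$-quasi-geodesics.
Let $\theta_F$ be the law of $\zeta$. We have
\begin{equation}\label{eq-theta}
\theta_F=\E\bigl[F(\omega(1))\theta_{F^{\omega(1)}}\bigr],\qquad \theta_F=F(b)\theta_{F^b}\quad (b\in\Gamma_i).
\end{equation}
The second equality holds because $F(b\omega(t))$ stays at bounded distance from $F(\omega(t))$.

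By the first equality and the remark above, the largest mass of an atom of $\theta_F$ does not change along $\omega$.
On the event that $\zeta$ is an atom, this mass tends to one by L\'evy's zero-one law.
Hence $\theta_F$ is either a point mass or non-atomic.
We call $j$ {\it thick} for $(F,i)$ if $\lambda>0$ and $\theta_F$ is non-atomic.
Thickness does not change along $\omega$ or under $\Gamma_i$.
If $j$ is not thick, then two independent random rays in $T_i$ almost surely satisfy
\begin{equation}\label{eq-thin}
d_j(F(\omega(t)),F(\omega'(t)))=o(t).
\end{equation}

Let $r(F)$ be the least integer such that, for each thick pair of indices, three independent points with law $\theta_F$ have all their Gromov products at $o_j$ at most $r(F)$ with probability greater than $1/2$.
Let $j$ be thick for $(F,i)$, let $x\in T_i$ be positive, and let $b\in\Gamma_i$ be a product of positive elements and an element of $A$.
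By \eqref{eq-theta}, some triple of boundary points has its center within $r(F^x)+C$ of $F(x)o_j$ and within $r(F^{xb})+C$ of $F(xb)o_j$. Thus
\begin{equation}\label{eq-tight}
d_j(F(x),F(xb))\leq r(F^x)+r(F^{xb})+C.
\end{equation}
Suppose that $F$ has law $\nu$, that $x=\omega_i(t)$, and that $b$ is either $\omega_{i'}(t)$ with $i'\neq i$ or an element of $A$.
Then $F^x$ and $F^{xb}$ have law $\nu$.
The probability that the right hand side of \eqref{eq-tight} exceeds $R$ therefore tends to zero as $R\to\infty$, uniformly in $t$ and $b$.

\subsection{The families $\calv_i$}

For distinct $\zeta,\zeta'\in\partial X_j$, let $\calv(\zeta,\zeta')$ be the set of $V\in\mathbf{Y}_j$ that separate $\{x\in G_0\mid xo_j\in U\}$ from $\{x\in G_0\mid xo_j\in U'\}$ for some neighborhoods $U$ of $\zeta$ and $U'$ of $\zeta'$.
If a line from $\zeta$ to $\zeta'$ has large projection to the convex set $\calc(V)$, then it fellow-travels $\calc(V)$ along a long segment, and points near $\zeta$ and $\zeta'$ project to opposite sides of that segment.
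Hence
\begin{equation}\label{eq-line}
d_V(p,p')\leq C\quad\text{for $p,p'$ on such a line and $V\in\mathbf{Y}_j\setminus\calv(\zeta,\zeta')$}.
\end{equation}
We define $\calv_i(F)$ as the set of domains that, for some $j$ thick for $(F,i)$, belong to $\calv(\zeta,\zeta')$ with positive $\theta_F\times\theta_F$-probability.
By \eqref{eq-theta}, for $b\in\Gamma_i$ and positive $x\in T_i$,
\begin{equation}\label{eq-equiv}
F(b)\calv_i(F^b)=\calv_i(F),\qquad F(x)\calv_i(F^x)\subset\calv_i(F).
\end{equation}
Let $W_i(F)$ be the possibly disconnected subsurface filled by $\calv_i(F)$.

\begin{lem}\label{lem-two}
We have $|\chi(W_i(F))|\geq 2$.
\end{lem}

\begin{proof}
Otherwise $\calv_i(F)\subset\{Y\}$ for a one-holed torus $Y$.
Take independent random rays $\omega$, $\omega'$ in $T_i$, and put $y=F(\omega(t))$ and $y'=F(\omega'(t))$.
If $j$ is thick, then almost surely $\calv(\zeta,\zeta')\subset\{Y\}$, and $yo_j$, $y'o_j$ lie within $o(t)$ of points $p$, $p'$ on a line from $\zeta$ to $\zeta'$.
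By \eqref{eq-line}, for a large $K$ and any $V\in\mathbf{Y}_j\setminus\{Y\}$,
\[[d_V(y,y')]_K\leq 3[d_V(yo_j,p)]_{K/3}+3[d_V(p',y'o_j)]_{K/3}.\]
If $j$ is not thick, we have \eqref{eq-thin}.
Theorem \ref{thm-bbf} now shows that almost surely
\[\sum_{V\neq Y}[d_V(y,y')]_K=o(t),\]
the sum being over non-annular domains.
Given $\delta>0$ and a large $t$, some value of $y'$ thus makes this sum at most $\delta t$ for at least $2^{t-1}$ values of $\omega(t)$.
Since $d(y,y')\leq 2Lt$ and $F$ is at most $L$-to-one, this contradicts Lemma \ref{lem-count} (ii).
\end{proof}

\begin{lem}\label{lem-disj}
If $i\neq i'$, then $W_i(F)$ and $W_{i'}(F)$ are disjoint.
\end{lem}

\begin{proof}
There are countably many domains.
It is thus enough to show that $V$ and $V'$ are disjoint when $V\in\calv_i(F)$ and $V'\in\calv_{i'}(F)$ on a set of positive measure.
Take two random rays in $T_i$ and two in $T_{i'}$, all independent, and let $x$, $x'$ and $y$, $y'$ be their positions at time $t$.
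With positive probability $\eta$, the domain $V$ separates neighborhoods of the limits of the first pair, and $V'$ does so for the second pair.

Apply \eqref{eq-tight} to the four points $xy$, $xy'$, $x'y$, $x'y'$ in both directions.
Choose $R$, independent of $t$, so that all eight distances are at most $R$ outside an event of probability $\eta/2$.
For large $t$, there is then an outcome in which $V$ separates $\{F(xy),F(xy')\}$ from $\{F(x'y),F(x'y')\}$ and $V'$ separates $\{F(xy),F(x'y)\}$ from $\{F(xy'),F(x'y')\}$.
Lemma \ref{lem-sep} (i) applies.
\end{proof}

\begin{lem}\label{lem-four}
If $(n,l)=(k,m)$, then each $\calv_i(F)$ consists of a single four-holed sphere.
\end{lem}

\begin{proof}
The last two lemmas give $|\chi(W_i(F))|=2$ for each $i$.
Each $W_i(F)$ is filled by finitely many members of $\calv_i(F)$.
By countability, we may restrict to a set of positive measure on which these members, and hence the $W_i$, are fixed.
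Let $\tau$ be the multicurve of domains disjoint from all of them.

For each chosen $V\in\calv_i(F)$, take its own pair of independent random rays in $T_i$, with positions $x_V$, $x_V'$ at time $t$.
As in the last proof, \eqref{eq-tight} provides $t$ and $\eta>0$ with the following property.
For every $v\in A$, with probability at least $\eta$, each chosen $V$ separates $\{F(x_V),F(x_Vv)\}$ from $\{F(x'_V),F(x'_Vv)\}$.
When this happens, Lemma \ref{lem-sep} (ii) gives $d_W(1,F(v))\leq D$ for all $W\notin\tau$, where $D$ depends only on $t$ and $L$.

For any $N$, some $F$ therefore satisfies these inequalities for at least $\eta N^m$ elements $v\in\{1,\ldots,N\}^m$.
Lemma \ref{lem-flat} (i) implies $|\tau|\geq m$.
By \eqref{eq-count}, we have $\xi(W_i)=1$ for each $i$.
Since $|\chi(W_i)|=2$, it is a four-holed sphere.
\end{proof}

\subsection{Proofs of Proposition \ref{prop-ray} and Theorem \ref{thm-rank}}

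\begin{proof}[Proof of Proposition \ref{prop-ray}]
If $\mathscr{X}$ is non-empty, it carries a stationary measure.
Lemmas \ref{lem-two} and \ref{lem-disj} then give $2n\leq 2g-2$, which is (i).

Let $(n,l)=(k,m)$, and let $\nu$ be stationary.
The multicurve $\sigma(F)=\bigcup_i\partial W_i(F)$ cuts $S$ into four-holed spheres.
By \eqref{eq-equiv} and Lemma \ref{lem-four}, we have $F(x)\sigma(F^x)=\sigma(F)$ for positive $x\in T_i$.
If $\sigma_1$ and $\sigma_2$ are two such multicurves, then $\{y\in G\mid y\sigma_1=\sigma_2\}$ is bounded for $\check\rho$, because $\sigma_2$ crosses every domain counted by $\check\rho$.
As $\sigma(F^{\omega(s)})$ has the same law for all $s$, the variables $\check\rho(1,F(\omega(s)))$ are bounded in probability.
They are at most $CLs$, so
\begin{equation}\label{eq-zero}
\int\E\,\check\rho(1,F(\omega(s)))\,d\nu(F)=o(s).
\end{equation}

Suppose that (ii) fails, so that $\E\,\check\rho(1,F_q(\omega(t_q)))\geq\epsilon t_q$ with $F_q\in\mathscr{X}$ and $t_q\to\infty$.
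For some $\epsilon'>0$, the same inequality with $\epsilon/2$ holds for $F_q^b$ whenever $b\in\Gamma_i$ has length at most $\epsilon't_q$.
Form $\nu_q$ as in \eqref{eq-avg}, with $0\leq s_i<t_q$ and all other coordinates in $[0,\epsilon't_q/(k+m)]$.
Cut the ray in $T_i$ into blocks of length $s$ and use the triangle inequality.
For a weak limit $\nu$, the integral in \eqref{eq-zero} is then at least $\epsilon s/2$ for every $s$, a contradiction.
\end{proof}

We call a multicurve {\it full} if it consists of $m$ meridians cutting $S$ into $k$ four-holed spheres $Y_1,\ldots,Y_k$.
Thickening any connected four-valent graph with $k$ vertices gives such a multicurve $\sigma$.
Every curve in $Y_i$ is a meridian.
We choose a free group $T_i$ of rank two generated by twists about curves in $Y_i$, and obtain the subgroup
\begin{equation}\label{eq-gamma}
\Gamma_\sigma=T_1\times\cdots\times T_k\times A_\sigma<\calh.
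\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-rank}]
Finitely generated subgroups of virtually free groups are undistorted.
By (P2), the group $T_1\times\cdots\times T_k$ is thus undistorted in $G$, and so in $\calh$.
Since $\calh_0$ has finite index in $\calh$, any coarse embedding of $F_2^n$ into $\calh$ is at bounded distance from a map that is admissible for some $L$, with $l=0$.
Proposition \ref{prop-ray} (i) gives $n\leq g-1$.
\end{proof}

\section{Parallel trees}\label{sec-tree}

From now on, we assume $g\geq 3$ and $(n,l)=(k,m)$.
Proposition \ref{prop-ray} allows us to replace $\rho$ by $\hat\rho$, whose rank is the number of trees in $\Gamma$.
We use this to prove the following statement, which has no exceptional set.

\begin{prop}\label{prop-flat}
There is $D$ depending only on $L$ with the following property.
For any admissible map $F$, there is a multicurve $\sigma'$ of $m$ non-separating curves such that $\diam\pi_W(F(A))\leq D$ for all $W\notin\sigma'$.
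\end{prop}

\subsection{Trees in the asymptotic cone}

\begin{lem}\label{lem-cone}
There is $\kappa>0$ depending only on $L$ with the following property.
Let scales $s_q\to\infty$ and three sequences $(F_q)$ of admissible maps be given.
Then there are rooted trees $\Theta_q$ and $1$-Lipschitz maps $\iota_{i,q}\colon\Theta_q\to T_i$ sending the root to $1$ such that
\begin{enumerate}
\item the ultralimit $\Theta$ of $\Theta_q/s_q$ is a complete $\mathbb{R}$-tree, each point of which is the center of arbitrarily long tripods;
\item for each of the three sequences, the maps $z\mapsto F_q(\iota_{1,q}(z_1)\cdots\iota_{k,q}(z_k))$ converge to a Lipschitz map $\Theta^k\to\calu$ multiplying all distances by at least $\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $N$.
Take the ball of radius $N^2$ in the trivalent tree, and subdivide each edge into $\lceil s/N\rceil$ edges.
For each $i$, label the new edges by independent random generators of $T_i$, and let $\iota_i$ multiply the labels along the path from the root.
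We write $\iota(z)=\iota_1(z_1)\cdots\iota_k(z_k)$.

Let $z$, $z'$ be distinct $k$-tuples of original vertices, at $\ell^1$-distance $t$.
After exchanging them if necessary, for some $i$ at least $t/2k$ edges lie on the path from the root to $z_i$ but not on that to $z_i'$.
Condition on all other labels.
Then $\iota(z')$ is determined, and $\iota(z)$ is uniform on at least $2^{t/2k}$ points at mutual distance at most $2t$.
By Lemma \ref{lem-count} (i), there is $\kappa_0>0$ depending only on $L$ such that, for large $t$, at most $2^{t/4k}$ of these points are sent by $F$ within $\rho$-distance $\kappa_0t$ of $F(\iota(z'))$.

Next, join $z$ and $z'$ to the root by segments in the coordinate directions.
Proposition \ref{prop-ray} (ii) shows that $\check\rho(F(\iota(z)),F(\iota(z')))$ has expectation $o(s)$ for fixed $N$.
By \eqref{eq-rho}, there is $\kappa>0$ such that $\hat\rho(F(\iota(z)),F(\iota(z')))\geq\kappa t$ with probability tending to one as $s\to\infty$, uniformly in $F$.

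The number of pairs $(z,z')$ depends only on $N$.
If $s=s_q$ and $N=N_q\to\infty$ slowly enough, then some labeling works for all pairs and all three maps.
The original vertices become dense in $\Theta$, and both assertions follow.
\end{proof}

A {\it slice} is a map $T\to\calh_0$ obtained by restricting an admissible map to one of the factors $T_i$.

\begin{lem}\label{lem-pin}
For $0<\eta<\kappa$, there is $s_0$ depending only on $\eta$ and $L$ with the following property.
If two slices $\phi$, $\phi'$ are at finite distance from each other, then for any integer $s\geq s_0$ and any $x,a\in T$ at distance at most $s$,
\[\hat\rho\bigl(\phi(x),\mu(\phi(x),\phi(a),\phi'(x))\bigr)\leq\eta s.\]
\end{lem}

\begin{proof}
For fixed $\phi$ and $\phi'$, the left hand side is bounded, so the inequality holds for all large $s$.
Suppose that the lemma fails.
We can then find slices $\phi_q$, $\phi_q'$ and scales $s_q\to\infty$ such that the inequality fails at scale $s_q$ for some $x_q$, $a_q$, but holds everywhere at scale $2s_q$.
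We may assume that these slices are the restrictions of admissible maps $F_q$, $F_q'$ to $T_1$.

Apply Lemma \ref{lem-cone} to the three maps $F_q(x_q\,\cdot\,)$, $F_q(a_q\,\cdot\,)$ and $F_q'(x_q\,\cdot\,)$.
By Theorem \ref{thm-bow}, their limits are median embeddings of $\Theta^k$ with convex images.
Choose points of $\Theta_q$ at distance $2s_q$ from the root in three different directions, and let $b_q^1,b_q^2,b_q^3\in T_1$ be their images under $x_q\iota_{1,q}$.
Let $p$, $\bar p$, $p_j$, $p'$, $p_j'$ be the points of $\calu$ given by $\phi_q(x_q)$, $\phi_q(a_q)$, $\phi_q(b^j_q)$, $\phi'_q(x_q)$, $\phi_q'(b^j_q)$, respectively. Then
\begin{equation}\label{eq-med}
p=\mu(p_1,p_2,p_3),\qquad p'=\mu(p_1',p_2',p_3').
\end{equation}

\begin{claim}
No two half-spaces that cut $E=\{p,\bar p,p_1,p_2,p_3\}$ cross.
\end{claim}

\begin{proof}
Put $\Pi=\Theta^{k-1}$, with root $o$.
Fix the first coordinate of $F_q$ at $x_q$, $a_q$ or $b_q^j$, and let the other tree coordinates vary along $\iota_{2,q},\ldots,\iota_{k,q}$.
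For each $e\in E$, this gives a bilipschitz median embedding $J_e\colon\Pi\to\calu$ with convex image and $J_e(o)=e$.
These embeddings are at bounded distance from each other.

Let $P_e$ be the gate to $J_e(\Pi)$.
The map $J_e^{-1}P_eJ_{e'}$ is a median endomorphism of $\Pi$ at bounded distance from the identity.
Each point of $\Pi$ is the median of the ends of long tripods, and this median does not change when the ends move a bounded distance.
Hence $P_eJ_{e'}=J_e$.
It follows that a half-space cutting one $J_e(\Pi)$ has the same preimage under all $J_{e'}$.
A half-space separating $e$ from $e'$ therefore cuts none of these sets, and separates $J_e(\Pi)$ from $J_{e'}(\Pi)$.

Choose $k-1$ pairwise crossing half-spaces cutting $J_p(\Pi)$, one for each factor of $\Pi$.
Every half-space cutting $E$ crosses all of them.
Two crossing half-spaces cutting $E$ would thus contradict the rank bound.
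\end{proof}

The failure at scale $s_q$ gives $\mu(p,\bar p,p')\neq p$.
Some half-space $H$ therefore contains $\bar p$ and $p'$ but not $p$.
The inequality at scale $2s_q$, applied at $b_q^j$, shows that $\mu(p_j,p,p_j')$ is within $2\eta$ of $p_j$, whereas $p$ is at distance at least $2\kappa$ from $p_j$.
Some half-space $H_j$ therefore contains $p_j$ and $p_j'$ but not $p$.

By the claim, any two of $H$, $H_1$, $H_2$, $H_3$ are nested or disjoint.
By \eqref{eq-med}, none of them contains two of $p_1$, $p_2$, $p_3$.
In particular, $H_1$, $H_2$, $H_3$ are pairwise disjoint.
Again by \eqref{eq-med}, $H$ contains two of the $p_j'$, say $p_1'$ and $p_2'$.
It meets both $H_1$ and $H_2$, and so contains both.
It then contains $p_1$ and $p_2$, a contradiction.
\end{proof}

\subsection{Proof of Proposition \ref{prop-flat}}

\begin{lem}\label{lem-anchor}
There is $s$ depending only on $L$ with the following property.
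For any non-empty family $\Phi$ of slices at pairwise finite distance, there are $a\in T$ of length at most $s$ and a wide domain separating $\{\phi(1)\}_{\phi\in\Phi}$ from $\{\phi(a)\}_{\phi\in\Phi}$.
\end{lem}

\begin{proof}
Let $\eta$ be small and $s$ large, and fix $\phi_0\in\Phi$.
By Lemma \ref{lem-cone}, there is $a$ of length at most $s$ such that $u=\phi_0(1)$ and $u'=\phi_0(a)$ satisfy $\hat\rho(u,u')\geq\kappa s/2$.
For a wide domain $V$, we put
\[\alpha_V=\sup_{\phi\in\Phi}d_V\bigl(u,\mu(u,u',\phi(1))\bigr),\qquad \beta_V=\sup_{\phi\in\Phi}d_V\bigl(u',\mu(u,u',\phi(a))\bigr).\]
Both are at most $d_V(u,u')+C$.
We first show that, for a large $K$ depending only on $g$,
\begin{equation}\label{eq-sup}
\sum_V[\alpha_V]_K\leq C\eta s+C.
\end{equation}

Consider the finitely many wide $V$ of a given complexity with $\alpha_V\geq K$.
Any two of them are disjoint or overlap.
They carry a partial order $\prec$ in which exactly the overlapping pairs are comparable, and $V\prec W$ implies $d_W(u,\partial V)\leq C$ and $d_V(u',\partial W)\leq C$ (Section 3 of \cite{clm}).
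There are at most $k$ maximal elements.
For each maximal $W$, choose $w=\mu(u,u',\phi(1))$ with $d_W(u,w)\geq\alpha_W-1$.
If $V\prec W$, then $d_W(w,\partial V)$ is large.
By (P3), we have $d_V(w,u')\leq C$, and so $d_V(u,w)\geq\alpha_V-C$.
Lemma \ref{lem-pin} gives $\hat\rho(u,w)\leq\eta s$, and the distance formula for $\hat\rho$ proves \eqref{eq-sup}.
The same bound holds for $\beta_V$.

Suppose that no wide domain separates the two sets.
By hyperbolicity, we then have $d_V(u,u')\leq\alpha_V+\beta_V+C$ for all wide $V$.
The distance formula and \eqref{eq-sup} give $\kappa s/2\leq C\eta s+C$, with $C$ independent of $\eta$ and $s$.
This is false for small $\eta$ and large $s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-flat}]
For each $i$, the slices $x\mapsto F(bx)$ on $T_i$, with $b\in\Gamma_i$, are at pairwise finite distance.
Lemma \ref{lem-anchor} gives $a_i\in T_i$ of bounded length and a wide domain $V_i$ separating $F(\Gamma_i)$ from $F(a_i\Gamma_i)$.
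Lemma \ref{lem-sep} (i), applied to the images of $1$, $a_i$, $a_{i'}$ and $a_ia_{i'}$, shows that $V_1,\ldots,V_k$ are pairwise disjoint.
Let $\sigma'$ be the multicurve of domains disjoint from all of them.
Since $A\subset\Gamma_i$ for every $i$, Lemma \ref{lem-sep} (ii) gives the required bound for $W\notin\sigma'$.

Lemma \ref{lem-flat} (i) implies $|\sigma'|\geq m$.
By \eqref{eq-count}, equality holds and each $V_i$ is a four-holed sphere.
A separating curve cuts off a subsurface of odd Euler characteristic, so $\sigma'$ contains none.
\end{proof}

\section{Construction of $\psi$ and its simpliciality}\label{sec-psi}

We fix a coarse embedding $f\colon\calh\to\calh_0$.
It is also a coarse embedding into $G$.
For a full multicurve $\sigma$ and any $x\in\calh$, the map $\gamma\mapsto f(x\gamma)$ on the group \eqref{eq-gamma} is admissible, with $L$ depending only on $\Gamma_\sigma$ and $\alpha_\pm$.
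Our goal is the following:

\begin{prop}\label{prop-psi}
There is an injective simplicial map $\psi\colon\cald\to\cald$ with the following property.
For each non-separating meridian $c$, there is $D$ depending only on $c$ and $\alpha_\pm$ such that $\psi(xc)$ is $D$-short at $f(x)$ for all $x\in\calh$.
\end{prop}

We say that a multicurve $\tau$ of meridians is {\it matched} with a multicurve $\tau'$ if $f(A_\tau)$ is at finite Hausdorff distance from $A_{\tau'}$.
In this case $|\tau|=|\tau'|$, and $\tau'$ is the set of domains on which $f(A_\tau)$ has unbounded projection.
Note that $xA_\tau$ is at finite Hausdorff distance from $A_{x\tau}$.

\begin{lem}\label{lem-match}
The following assertions hold.
\begin{enumerate}
\item If $\diam\pi_W(f(xA_\tau))$ is bounded over all $W\notin\tau'$, then $|\tau'|\geq|\tau|$. If equality holds, then $x\tau$ is matched with $\tau'$.
\item If $\tau_1$, $\tau_2$ are matched with $\tau_1'$, $\tau_2'$, then $\tau_1\cap\tau_2$ is matched with $\tau_1'\cap\tau_2'$.
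\item If $\tau$ is matched with $\tau'$, then $\tau'$ consists of meridians and determines $\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion (i) follows from Lemma \ref{lem-flat}, because a coarse embedding of $\Z^a$ into itself has coarsely dense image (see \cite{kk}).
The intersection of bounded neighborhoods of two subgroups lies in a bounded neighborhood of their intersection, and $A_{\tau_1}\cap A_{\tau_2}=A_{\tau_1\cap\tau_2}$.
Using this on both sides of the coarse embedding $f$, we obtain (ii).
In (iii), the group $A_{\tau'}$ lies in finitely many cosets $\calh u$.
Each twist in it thus has a non-zero power in $\calh$, and Theorem \ref{thm-known} (iii) applies.
The last statement follows from (ii) by comparing cardinalities.
\end{proof}

\begin{lem}\label{lem-ns}
Each non-separating meridian $c$ is matched with a non-separating meridian $\psi(c)$.
There is $D$ depending only on $c$ and $\alpha_\pm$ such that for all $x\in\calh$,
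\begin{enumerate}
\item $\diam\pi_W(f(x\langle t_c\rangle))\leq D$ for every $W\neq\psi(xc)$;
\item $\psi(xc)$ is $D$-short at $f(x)$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a full multicurve $\sigma\ni c$ whose dual graph has no loops.
This is possible since $k\geq 2$ and $\calh$ is transitive on non-separating meridians.
For each $e\in\sigma\setminus\{c\}$, the two pieces adjacent to $e$ form a six-holed sphere when glued along $e$.
Twisting about a curve in it that crosses $e$, we obtain a full multicurve containing $c$ but not $e$.
Thus $\{c\}=\sigma_1\cap\cdots\cap\sigma_q$ for some full multicurves $\sigma_a$.

By Proposition \ref{prop-flat} and Lemma \ref{lem-match} (i), each $x\sigma_a$ is matched with a multicurve $\sigma_a'$ of non-separating curves.
The projections of $f(xA_{\sigma_a})$ to all other domains are uniformly bounded.
By Lemma \ref{lem-match} (ii), the curve $xc$ is matched with $\bigcap_a\sigma_a'$, which is therefore a single curve.
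This gives (i), and (ii) follows from Lemma \ref{lem-flat} (ii).
\end{proof}

Let $c$ and $e$ be disjoint non-separating meridians.
By Lemma \ref{lem-ns} (ii), the curve $\psi(c)$ is short along $f(\langle t_e\rangle)$, while this set has unbounded projection to $\psi(e)$.
Hence $\psi(c)$ does not cross $\psi(e)$.
By Lemma \ref{lem-match} (iii), the map $\psi$ is injective and simplicial on non-separating meridians.

We now extend it.
For each separating meridian $c$, choose a multicurve $\tau_c$ of non-separating meridians such that $P_c=\tau_c\cup\{c\}$ is a pants decomposition.
One is obtained by thickening a trivalent graph with exactly one separating edge.

\begin{lem}\label{lem-s}
For each separating meridian $c$, there is a meridian $\psi(c)$ such that
\begin{enumerate}
\item $P_c$ is matched with $\psi(\tau_c)\cup\{\psi(c)\}$;
\item the projection to $\psi(c)$ is bounded on $f(A_{\tau_c})$ and unbounded on $f(\langle t_c\rangle)$;
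\item for some $D$, the curve $\psi(c)$ is $D$-short at $f(x)$ whenever $x\in\calh$ commutes with $t_c$.
\end{enumerate}
\end{lem}

\begin{proof}
Each $e\in\tau_c$ lies in a component of complexity one of the complement of $P_c\setminus\{e\}$.
If this component is a one-holed torus, then its boundary is $c$.
As $g\geq 3$, this happens for at most one $e$.
For every other $e$, the component is a four-holed sphere, and we choose in it a curve $e^*\neq e$ dividing its boundary components as $e$ does.
This is a non-separating meridian disjoint from $c$.
Let $E$ consist of $\tau_c$ and the curves $e^*$.

Fix $x\in\calh$, and let $V$ be the component of complexity one of the complement of $\psi(x\tau_c)$.
Its boundary curves are non-separating, so there are at least two of them.
One is thus $\psi(xe)$ with $e^*$ defined.
The curve $\psi(xe^*)$ lies in the component of complexity two of the complement of $\psi(x(\tau_c\setminus\{e\}))$.
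There, $\psi(xe)$ is the only curve that does not cross $V$.
By injectivity, $\psi(xe^*)$ crosses $V$, and so it misses at most one curve in $V$.
We obtain a multicurve $P'_x\supset\psi(x\tau_c)$ such that every domain not in $P'_x$ is crossed by a curve of $\psi(xE)$.
Since $t_c$ fixes each curve of $E$, Lemma \ref{lem-ns} (ii) gives
\begin{equation}\label{eq-axis}
\diam\pi_W(f(x\langle t_c\rangle))\leq D_1\qquad (W\notin P_x'),
\end{equation}
with $D_1$ independent of $x$.

Take $x=1$.
By \eqref{eq-axis} and Lemma \ref{lem-ns} (i), the projections of $f(A_{P_c})$ to domains not in $P_1'$ are uniformly bounded.
Lemma \ref{lem-match} shows that $P_c$ is matched with $P_1'$, and we define $\psi(c)$ as the curve of $P_1'\setminus\psi(\tau_c)$.
By Lemma \ref{lem-ns} (i), the projection to $\psi(c)$ is uniformly bounded on the images of all cosets of $A_{\tau_c}$ in $A_{P_c}$.
It is unbounded on $f(A_{P_c})$, and hence on $f(\langle t_c\rangle)$.
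If $x$ commutes with $t_c$, then it is also unbounded on $f(x\langle t_c\rangle)$.
Assertion (iii) follows from \eqref{eq-axis} and Lemma \ref{lem-flat} (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-psi}]
For any disjoint meridians $c$ and $e$, Lemmas \ref{lem-ns} and \ref{lem-s} show that $\psi(c)$ is short along $f(\langle t_e\rangle)$ and that this set has unbounded projection to $\psi(e)$.
Hence $\psi$ is simplicial.

Suppose $\psi(c)=\psi(e)$, where $c$ is separating and $e\neq c$.
If $e$ is non-separating, put $P_e=\{e\}$.
In either case $c\notin P_e$, so $P_c\cap P_e\subset\tau_c$.
By Lemma \ref{lem-match} (ii), the multicurve $P_c\cap P_e$ is matched with a multicurve containing $\psi(c)$.
This contradicts Lemma \ref{lem-s} (ii), and $\psi$ is injective.
The statement on shortness is Lemma \ref{lem-ns} (ii).
\end{proof}

\section{Injective maps of the disk complex}\label{sec-disk}

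Superinjective maps of $\cald$ are studied in \cite{hensel}.
Our map is only known to be injective.
Following \cite{kida}, we prove surjectivity on links and then appeal to connectivity.

\begin{prop}\label{prop-onto}
Any injective simplicial map $\psi\colon\cald\to\cald$ is an automorphism.
\end{prop}

For a multicurve $\tau$, we write $S_\tau$ for $S$ cut along $\tau$.
If $\Sigma$ is a cut system, then $S_\Sigma$ is a sphere with $2g$ holes, and the link of $\Sigma$ in $\cald$ is the whole curve complex of $S_\Sigma$.

\begin{lem}\label{lem-link}
If $\Sigma$ is a cut system, then so is $\psi(\Sigma)$, and $\psi$ is induced on the link of $\Sigma$ by a homeomorphism $S_\Sigma\to S_{\psi(\Sigma)}$.
\end{lem}

\begin{proof}
Call two curves of $S_\Sigma$ {\it related} if each completes one and the same multicurve $\tau\supset\Sigma$ to a pants decomposition.
Their images then lie in the only component of $S_{\psi(\tau)}$ of positive complexity, and so in one component of $S_{\psi(\Sigma)}$.
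Two adjacent curves of a pants decomposition of $S_\Sigma$ form an edge of a pentagon in the curve graph of a five-holed sphere.
Both are related to the opposite vertex.
Since the curve complex of $S_\Sigma$ is connected, all of its vertices are sent into one component $R$ of $S_{\psi(\Sigma)}$.

Injectivity gives $\xi(R)\geq 2g-3$, which is the total complexity of $S_{\psi(\Sigma)}$.
By Theorem \ref{thm-known} (iv), the map is induced by a homeomorphism $S_\Sigma\to R$.
Thus $\chi(R)=\chi(S)$ and $R=S_{\psi(\Sigma)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-onto}]
Let $\Sigma$ be a cut system and $c\in\Sigma$.
For a curve $e$ in $S_\Sigma$, the set $(\Sigma\setminus\{c\})\cup\{e\}$ is a cut system exactly when $e$ separates the two boundary components coming from $c$.
The homeomorphism in Lemma \ref{lem-link} induces a bijection on partitions of the boundary components into two sets of size at least two.
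As $\psi$ preserves cut systems, the partitions separating the two copies of $c$ go to partitions separating the two copies of $\psi(c)$.
These two sets of partitions have the same finite cardinality, so the first goes onto the second.

Any cut system obtained from $\psi(\Sigma)$ by replacing one curve with a disjoint one is therefore the image of a cut system.
By Theorem \ref{thm-known} (ii), every cut system is such an image.
Each simplex of $\cald$ lies in the join of some cut system with its link.
By Lemma \ref{lem-link}, it is the image of a simplex.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-proof}

Let $f\colon\calh\to\calh$ be a coarse embedding.
Moving its values a uniformly bounded distance, we may assume that they lie in $\calh_0$.
By Propositions \ref{prop-psi} and \ref{prop-onto} and Theorem \ref{thm-known} (i), the map $\psi$ is induced by some $h\in\calh$.

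Fix non-separating meridians $c_1,\ldots,c_q$ that fill $S$.
For each $x\in\calh$, the curves $hxc_a$ are $D$-short at $f(x)$, where $D$ depends only on $\alpha_\pm$.
The element $f(x)^{-1}hx$ thus sends $(c_1,\ldots,c_q)$ into a finite set of tuples depending only on $D$.
The stabilizer of this tuple is finite, so $f(x)^{-1}hx$ lies in a finite subset of $\calh$ depending only on $D$.
This is the required bound.

If left translation by $h$ is at bounded distance from the identity, then the conjugacy class of $h$ in $\calh$ is finite.
It then commutes with a non-zero power of every twist about a meridian, and so fixes every meridian.
By Theorem \ref{thm-known} (i), it is trivial.
This proves uniqueness and completes assertion (i).

Let $\Lambda$ be a finitely generated group, and let $u\colon\Lambda\to\calh$ be a quasi-isometry with quasi-inverse $\bar u$.
The maps $x\mapsto u(\lambda\bar u(x))$, with $\lambda\in\Lambda$, are quasi-isometries of $\calh$ with uniform constants.
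By assertion (i), each is uniformly close to left translation by a unique $h_\lambda\in\calh$.
Uniqueness shows that $\lambda\mapsto h_\lambda$ is a homomorphism.
Evaluating at $x=1$, we see that it is at bounded distance from $u$.
It is therefore a quasi-isometry, and has finite kernel and finite index image.
Assertion (ii) follows. \qed

\end{document}
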